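\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{condition}[theorem]{Condition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\SSS}{\mathfrak{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\Sol}{Sol}

\begin{document}

\title{Abelian threefolds with degree of irrationality four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A dominant rational map from a complex abelian threefold to $\PP^3$ has degree at least four. We show that degree four occurs for exactly two abelian threefolds: the cubes of the elliptic curves with $j$-invariants $0$ and $1728$. Every other abelian threefold thus has degree of irrationality at least five. The vanishing of traces of holomorphic forms leads to a linear differential equation for the fibres of the map, which we solve with the help of the Burau representation.
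\end{abstract}

\maketitle

\section{Introduction}

In this paper we find all complex abelian threefolds that admit a rational map of degree four onto projective space.

The \emph{degree of irrationality} $\irr(X)$ of a variety $X$ is the least degree of a dominant rational map $X\dashrightarrow\PP^{\dim X}$. For an abelian variety $A$ we have $\irr(A)\ge\dim A+1$, by Alzati--Pirola \cite{AP92}, and the problem is to decide when equality holds. For surfaces this has recently been settled. The values $3$ and $4$ both occur, by Tokunaga--Yoshihara \cite{TY} and Martin \cite{martin}, and there are no others, by Chen \cite{chen} and Chen--Stapleton \cite{CS}. Lee \cite{lee} showed that products of two elliptic curves have $\irr=3$, and Huang--Jiang--Yang \cite{HJY} proved that $\irr(A)=3$ if and only if $A$ has a polarization of type $(1,d)$ with $d$ dividing $6$.

Much less is known about threefolds; see the survey \cite{CM}. Colombo--Martin--Naranjo--Pirola \cite{CMNP} proved, by specialization, that a very general abelian threefold has $\irr(A)\ge5$. In the other direction, a rationality theorem of Colliot-Th\'el\`ene \cite{CT} gives $\irr(E_i^3)=4$, where $E_i=\CC/\ZZ[i]$. Put $E_\omega=\CC/\ZZ[\omega]$, with $\omega=e^{2\pi i/3}$. Our result, Theorem \ref{thm:main}, is that for an arbitrary complex abelian threefold
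\[
\irr(A)=4\quad\Longleftrightarrow\quad A\cong E_i^3\ \text{ or }\ A\cong E_\omega^3 .
\]
So the bound of \cite{CMNP} holds in dimension three with precisely two exceptions. In contrast with surfaces, the extremal examples have no moduli.

We start from the vanishing of traces of holomorphic forms, an idea of Mumford \cite{mumford} that also underlies \cite{AP92,voisin,CMNP,martin}. In Section \ref{sec:equation} we use it to attach a quartic polynomial to each general fibre of a degree four map, unless $A\cong E_i^3$. As a function of this polynomial, the fibre satisfies a linear differential equation. Section \ref{sec:homogeneous} describes the homogeneous solutions. In Section \ref{sec:infinity} we expand the fibre in homogeneous solutions, and deduce that a complex reflection group of order $648$ acts on $A$. The two maps of degree four are written down in Section \ref{sec:examples}.

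\subsection{Notation}
We work over $\CC$. Let $A=V/\Lambda$ be an abelian threefold. The indices $a,b,c,d$ run through $\{1,2,3,4\}$, and $j,l$ through $\{1,2,3\}$. Let $U\subset\CC^4$ be the space of vectors with coordinate sum zero, with the standard bilinear form $\ip{-}{-}$. The letter $\alpha$ runs through the six vectors $\epsilon_a-\epsilon_b\in U$ with $a<b$, where the $\epsilon_a$ are the standard basis.

\subsection{Traces}
Throughout Sections \ref{sec:equation}--\ref{sec:infinity} we fix a dominant map $A\dashrightarrow\PP^3$ of degree four. Let $Z\subset A^4$ be an irreducible component of the closure of the set of ordered general fibres, and write $z=(z_1,\dots,z_4)$ for the inclusion and for its local lifts to $V^4$. The stabilizer $G\subseteq\SSS_4$ of $Z$ is the monodromy group. If $G_c\subset G$ is the stabilizer of the index $c$, then
\begin{equation}\label{eq:galois}
\CC(Z)^{G}=\CC(\PP^3),\qquad \CC(Z)^{G_c}=z_c^*\CC(A).
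\end{equation}
The trace of a holomorphic form $\eta$ on $A$ is a holomorphic form on $\PP^3$. Hence
\begin{equation}\label{eq:trace}
z_1^*\eta+z_2^*\eta+z_3^*\eta+z_4^*\eta=0\qquad(\deg\eta>0).
\end{equation}
In particular $dz$ takes values in $V\otimes U$.

\subsection{Quartic polynomials}
The following calculations are classical; they belong to the Frobenius manifold of type $A_3$ and its Darboux--Egorov system \cite{dubrovin}.

For $p\in U$ let $P(x)=\prod_a(x-p_a)$, with critical points $y_j$ and critical values $v_j=P(y_j)$. Where the $y_j$ are distinct, the $v_j$ are local coordinates on $U/\SSS_4$. Put
\[
\partial_j=\partial/\partial v_j,\qquad \DD=\sum_j\partial_j,\qquad \EE=\sum_jv_j\partial_j=\tfrac14\sum_ap_a\,\partial/\partial p_a .
\]
A function $f$ has \emph{weight} $k$ if $\EE f=kf$. Where also the $p_a$ are distinct, let $e_j$ be the vector with coordinates $e_{ja}=1/(y_j-p_a)$. Partial fractions show that the $e_j$ form an orthogonal basis of $U$, and that for $j\ne l$
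\begin{equation}\label{eq:frame}
\ip{e_j}{e_j}=-\frac{P''(y_j)}{v_j},\quad
\ip{e_j}{dp}=-d\log v_j,\quad
\ip{de_j}{e_l}=\frac{d\log(v_j/v_l)}{(y_j-y_l)^2}.
\end{equation}

By a \emph{solution} we mean a local holomorphic map $\psi\colon U\to U$ such that $\partial_j\psi$ is proportional to $e_j$ for each $j$. Equivalently, its Jacobian matrix is diagonal in the basis $(e_j)$. Consider the operators
\[
M_w=\sum_\alpha\frac{\ip\alpha w}{\ip\alpha p}\,\alpha\ip\alpha-\qquad(w\in U).
\]
We have $M_{e_j}=-e_j\ip{e_j}-$ and $M_wp=4w$. So $\psi$ is a solution if and only if
\begin{equation}\label{eq:system}
d\psi=\sum_\alpha\ip\alpha{\EE\psi}\,\alpha\;d\log\ip\alpha p .
\end{equation}
In particular $\EE$ preserves solutions, and solutions of weight zero are constant.

Given a solution, define $H_j$ by $\partial_j\psi=P''(y_j)^{-1/2}H_je_j$. Pair the identity $\partial_l\partial_j\psi=\partial_j\partial_l\psi$ with $e_j$ and use \eqref{eq:frame}. We find
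\begin{equation}\label{eq:H}
\partial_j\psi_a=h_{ja}H_j,\qquad \partial_lH_j=\beta_{jl}H_l\quad(j\ne l),
\end{equation}
where
\[
h_{ja}=\frac{1}{P''(y_j)^{1/2}(y_j-p_a)},\qquad
\beta_{jl}=\frac{1}{P''(y_j)^{1/2}P''(y_l)^{1/2}(y_j-y_l)^2}
\]
have weights $-1/2$ and $-1$.

\section{The differential equation of a degree four map}\label{sec:equation}

\subsection{Imprimitive monodromy}

\begin{proposition}\label{prop:imprimitive}
If $G$ does not contain the alternating group, then $A\cong E_i^3$.
\end{proposition}

\begin{proof}
In this case $\CC(A)/\CC(\PP^3)$ has a proper intermediate field. So $A$ has a birational, hence regular, involution $\iota$ over $\PP^3$. We may assume $z_2=\iota z_1$ and $z_4=\iota z_3$. By \eqref{eq:trace}, every $\iota$-invariant holomorphic form $\eta$ of positive degree satisfies $z_3^*\eta=-z_1^*\eta$. The wedge product of two such forms must then vanish, and this forces the linear part of $\iota$ to be $-1$.

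Now all $2$-forms are invariant, so $J=dz_3\circ dz_1^{-1}$ satisfies $\bigwedge^2J=-1$. Thus $J$ is the scalar $\pm i$, and the image of $(z_1,z_3)$ is a translate of an abelian subvariety of $A^2$ tangent to the graph of $J$. It has degree one over the first factor, since $z_1$, $z_2$, $z_4$ have derivatives $1$, $-1$, $-J$ with respect to $z_1$. Hence $i\Lambda=\Lambda$, and $\Lambda$ is a free $\ZZ[i]$-module.
\end{proof}

Until Theorem \ref{thm:main} we therefore impose:

\begin{condition}\label{condition}
The group $G$ contains the alternating group. In particular it acts irreducibly on $U$.
\end{condition}

\subsection{Orthogonal frames}

\begin{lemma}\label{lem:fibres}
Let $F$ be a component of a general fibre of a $G$-equivariant rational map $Z\dashrightarrow\PP(U)$. If $x\in U$ and $\ip x{dz}$ vanishes on $F$, then $x=0$.
\end{lemma}

\begin{proof}
The tangent spaces of $F$ span the tangent space of a nonzero abelian subvariety $C\subset A^4$. The $F$ form an irreducible family and abelian subvarieties do not deform, so $C$ is independent of $F$, and hence $G$-invariant. The vectors $x$ with $\ip x{T_0C}=0$ form a proper $G$-invariant subspace of $U$.
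\end{proof}

\begin{lemma}\label{lem:frames}
There is a $G$-equivariant rational map $\pi=[p]\colon Z\dashrightarrow\PP(U)$ such that, at a general point, $P$ has distinct roots and distinct critical points, and
\[
\ip{e_j}{dz}=\lambda_j\tau_j
\]
for a basis $(\lambda_j)$ of $V$ and a basis $(\tau_j)$ of the cotangent space of $Z$.
\end{lemma}

\begin{proof}
Let $T$ be the tangent space at a general point, and write $\phi(x)=\ip x{dz}\colon T\to V$. Each $dz_a$ is of this form and is invertible. So for a general orthonormal basis $x_0,x_1,x_2$ of $U$, the operators $X=\phi(x_0)^{-1}\phi(x_1)$ and $Y=\phi(x_0)^{-1}\phi(x_2)$ are defined and invertible. For $2$-forms, \eqref{eq:trace} says
\begin{equation}\label{eq:XY}
\textstyle 1+\bigwedge^2X+\bigwedge^2Y=0 .
\end{equation}
In dimension three, $\bigwedge^2X$ is a multiple of the inverse transpose of $X$. Hence $X$ and $Y$ commute. Triangularize them, with diagonal entries $\xi_j$ and $\eta_j$, and put $f_j=x_0+\xi_jx_1+\eta_jx_2$. Then $\det\phi(x)$ is proportional to $\prod_j\ip{f_j}x$, so the unordered triple of lines $[f_j]$ is canonical, and no coordinate $f_{ja}$ vanishes. The diagonal of \eqref{eq:XY}, and \eqref{eq:trace} for $3$-forms, give
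\begin{equation}\label{eq:f}
\ip{f_j}{f_l}=0\quad(j\ne l),\qquad \sum_af_{1a}f_{2a}f_{3a}=0 .
\end{equation}

Suppose $f_1=f_2=f_3$. The first three power sums of its coordinates vanish, which leaves finitely many possibilities for $[f_1]$. So $[f_1]$ is constant on $Z$ and fixed by $G$, contradicting Condition \ref{condition}.

Suppose $f=f_1=f_2\ne f_3$. Then $f$ is isotropic, $f^\perp$ is spanned by $f$ and $f_3$, and $f_3$ is not isotropic. The map $[f]$ to the isotropic conic is nonconstant, by Condition \ref{condition}, and $[f_3]$ is determined by $[f]$ through \eqref{eq:f}. Rescale $f$ and $f_3$ to be functions of a parameter $t$ on the conic. Let $T=T'\oplus T_3$ be the decomposition into joint generalized eigenspaces. The $T'\wedge T_3$ block of \eqref{eq:XY} says that $\phi(f_3)$ kills $T'$, so $\phi(f_3)=\lambda\tau$ has rank one. Differentiate, multiply by $\tau$ and reduce modulo $\lambda$:
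\[
\tau\wedge dt\wedge\phi(\dot f_3)\equiv0 .
\]
Now $\ip{\dot f_3}f=-\ip{f_3}{\dot f}\ne0$, so $\phi(\dot f_3)$ maps $T'$ isomorphically to $V/\CC\lambda$. Hence $\tau\wedge dt=0$. Then $\ip{f_3}{dz}$ vanishes on the fibres of $[f]$, contradicting Lemma \ref{lem:fibres}.

So the $[f_j]$ are distinct, and the $f_j$ form an orthogonal basis. Then $X$ and $Y$ are simultaneously diagonalizable, and $\phi(f_j)=\lambda_j\tau_j$ with bases as claimed. Give $\CC^4$ the nondegenerate diagonal form with entries $f_{1a}f_{2a}f_{3a}$. By \eqref{eq:f} and $f_j\in U$, the vector $\mathbf 1=(1,1,1,1)$ is isotropic, and the three vectors $(1/f_{ja})_a$ are orthogonal to $\mathbf 1$ and to each other. Their images in the plane $\mathbf 1^\perp/\mathbf 1$ are nonzero, and therefore proportional. So after rescaling, $f_{ja}=1/(y_j-p_a)$ for a unique $[p]\in\PP(U)$ and distinct numbers $y_j$. As $f_j\in U$, these are the critical points of $P$. None of them is a root of $P$.
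\end{proof}

\begin{proposition}\label{prop:solution}
Near a general point of $Z$, the map $\pi$ has a lift $p$ to $U$ which is a local isomorphism, and such that $z$ is a $V$-valued solution, up to an additive constant. The lift is unique up to a constant factor.
\end{proposition}

\begin{proof}
Start with any lift. Differentiate $\ip{e_j}{dz}=\lambda_j\tau_j$, multiply by $\tau_j$, and compare coefficients of $\lambda_1,\lambda_2,\lambda_3$. By \eqref{eq:frame} we get
\[
d\tau_j\wedge\tau_j=0,\qquad d\log(v_j/v_l)\wedge\tau_j\wedge\tau_l=0 .
\]
By the second equation there is a unique $1$-form $\theta$ such that $d\log v_j+4\theta=a_j\tau_j$ for all $j$ and some functions $a_j$.

Suppose $a_3=0$. Then $d\log(v_j/v_3)=a_j\tau_j$ for $j=1,2$. These two ratios are local coordinates on $\PP(U)$ and $\pi$ is nonconstant, so we may assume $a_1\ne0$. Then $\tau_1$ vanishes on the fibres of $\pi$, contradicting Lemma \ref{lem:fibres}. Thus no $a_j$ is zero. It follows that $d\theta\wedge\tau_j=0$ for all $j$, so $\theta$ is closed. Multiplying $p$ by $\exp\int\theta$ gives $d\log v_j=a_j\tau_j$, which is the assertion.
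\end{proof}

Consequently $\EE$ is a $G$-invariant rational vector field on $Z$, and $\DD$ defines a $G$-invariant rational field of tangent lines.

\section{Homogeneous solutions}\label{sec:homogeneous}

\subsection{Walls}\label{sec:walls}

Let $k$ be a complex number, not in $\QQ_{\ge0}$, and put $q=e^{2\pi ik}$. In weight $k$, equation \eqref{eq:system} is the Jordan--Pochhammer system solved by the integrals
\begin{equation}\label{eq:integral}
\psi_a=\int P(x)^k\frac{dx}{x-p_a}
\end{equation}
(see \cite{DM}). It is integrable of rank three, with regular singularities along the hyperplanes $p_a=p_b$, and it is $\SSS_4$-equivariant. So its space $\Sol_k$ of solutions at a general base point is a representation of the braid group $B_4$.

A \emph{wall} is a path from the base point to a general point of a hyperplane $p_a=p_b$. Given a wall, we let $c$ be an index different from $a$ and $b$, and number the critical values so that $s=v_1$ vanishes on the hyperplane. Let $T\in B_4$ be the loop around $s=0$ in $U/\SSS_4$. These $T$ are the conjugates of the standard generators.

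Near the wall, $\beta_{jl}$ is holomorphic in $(s,v_2,v_3)$, and $h_{jc}$ is a holomorphic unit. Write $h=h_{1c}|_{s=0}$. For $\psi\in\Sol_k$, the vector $(H_j)$ has weight $k-1/2$. Together with \eqref{eq:H}, this is a first order system with a logarithmic pole along $s=0$, whose residue has rank one and eigenvalues $k-1/2$, $0$, $0$. We read off the following.

The solutions with holomorphic $(H_j)$ form a plane $\ker\sigma\subset\Sol_k$; we call them \emph{regular} at the wall. They are holomorphic in $p$, and are determined by the values of $H_2,H_3$ at a point of $s=0$. So for two linearly independent regular solutions, and any $d$, the $d$'th components restrict to algebraically independent functions on $s=0$. If $k\notin\frac12+\ZZ$, there is also a solution $r$ with
\[
r_c=s^{k+1/2}(h+O(s)),\qquad Tr=-qr .
\]
We then normalize $\sigma(r)=1$, and call $\psi-\sigma(\psi)r$ the \emph{regular part} of $\psi$. The same letters $r$ and $\sigma$ are used in all weights.

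\subsection{Monodromy}

For negative rational $k$, let $S_k\subseteq\Sol_k$ be the space of algebraic solutions. These are the vectors with finite orbit.

\begin{lemma}\label{lem:monodromy}
\begin{enumerate}[(i)]
\item No nonzero element of $\Sol_k$ is regular at all walls.
\item If $k\notin\QQ$, no line in $\Sol_k$ has finite orbit.
\item The space $S_k$ is zero unless $k$ has denominator $1$, $4$ or $6$. In these cases it has dimension $3$, $2$ and $3$, and $B_4$ acts through the reflection groups $\SSS_4$, $G_8$ and $G_{25}$, respectively. The representation depends only on $q$, and conjugating $q$ conjugates it.
\end{enumerate}
\end{lemma}

\begin{proof}
A solution that is regular at all walls extends to a homogeneous holomorphic map on $U$ of degree $4k$. This proves (i).

Let $T_m$ and $\sigma_m$ belong to the three standard generators. A vector killed by all $\sigma_m$ is $B_4$-invariant, hence regular at all walls. So the $\sigma_m$ are a basis of $\Sol_k^\vee$.

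Suppose $q=-1$. Then $T_m$ is unipotent and fixes $\ker\sigma_m$ pointwise. It is not the identity, for otherwise the monodromy would be trivial and the planes $\ker\sigma_m$ would coincide. So a vector with finite orbit is killed by every $\sigma_m$, and $S_k=0$.

Otherwise $T_m=1-(1+q)r_m\sigma_m$, and the braid relations give
\[
\sigma_1(r_3)=\sigma_3(r_1)=0,\qquad(1+q)^2\sigma_m(r_{m+1})\sigma_{m+1}(r_m)=q .
\]
These determine the representation, which is a form of the reduced Burau representation. If $k\notin\QQ$, a line with finite orbit must, for each $m$, either lie in $\ker\sigma_m$ or equal $\CC r_m$. It then equals $\CC r_m$ for two adjacent values of $m$. So $(1+q)^2=q$ and $q$ is a root of unity. This contradiction proves (ii).

The $r_m$ span the unique minimal submodule, and the matrix $((1+q)\sigma_m(r_n))$ has determinant $(1+q)(1+q^2)$. If $q=\pm i$, this submodule is a plane without a complement. So the monodromy group is infinite, and $S_k$ lies in the plane. If $q\ne\pm i$ is a root of unity, the representation is irreducible. Its invariant Hermitian form has a tridiagonal Gram matrix, with $|1+q|$ on the diagonal and $-1$ next to it, and so is definite if and only if $\operatorname{Re}q>0$. When the monodromy is finite this holds for all Galois conjugates of $q$, so $q$ has order $1$ or $6$.

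The groups are identified by Coxeter's presentations $G_8=B_3/\langle\!\langle T^4\rangle\!\rangle$ and $G_{25}=B_4/\langle\!\langle T^3\rangle\!\rangle$ \cite{coxeter}. For $q=\pm i$, note that $T_1T_3$ acts on the plane by the scalar $-q$, which lies in $G_8$.
\end{proof}

\begin{remark}\label{rem:count}
In each of the three cases, $\ker\sigma$ is the Hermitian complement of $r$ in $S_k$. There are $6$, $6$ and $12$ lines $\CC r$. For $G_{25}$ they are spanned, in suitable coordinates, by the three basis vectors and the nine vectors $(1,\omega^m,\omega^n)$. A plane contains at most four of these lines. The planes containing four are the nine planes $x_j=\omega^mx_l$, and any two of those share one of the lines. So the twelve lines are not covered by three planes. Also, as $T$ has order three, the pure braid group maps onto $G_{25}$.

When finitely many weights $k$ are involved, we may choose a wall at random, by taking the image of $T$ uniformly from its conjugacy class in the finite monodromy group of $\bigoplus S_k$. Then
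\begin{enumerate}[(i)]
\item a given nonzero $\psi\in S_k$ has $\sigma(\psi)=0$ with probability at most $1/2$;
\item a given line in $S_{-1/4}$ contains $r$ with probability at most $1/6$;
\item in $S_{-1/6}$, a given line contains $r$ with probability at most $1/12$; a given plane contains $r$ with probability at most $1/3$, and equals $\ker\sigma$ with probability at most $1/12$.
\end{enumerate}
\end{remark}

\subsection{Algebraicity}

\begin{lemma}\label{lem:branch}
Suppose a bounded solution with finitely many branches is ramified along a hypersurface germ, on which $P$ has distinct roots and critical points. Then some $v_j$ is constant on the hypersurface.
\end{lemma}

\begin{proof}
Let $n$ be a local equation, and let $\chi n^\nu$ be the lowest term with nonintegral exponent in the Puiseux expansion of the solution $\psi$. From $\ip{e_j}{d\psi}\wedge dv_j=0$ we get $\ip{e_j}\chi\,dn\wedge dv_j=0$ along $n=0$, for all $j$.
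\end{proof}

\begin{proposition}\label{prop:algebraic}
The lift $p$ in Proposition \ref{prop:solution} is algebraic over $\CC(Z)$.
\end{proposition}

\begin{proof}
Replace $Z$ by a smooth projective model on which $\pi$ is a morphism. The closed rational form $\vartheta=d\log(v_1v_2v_3)$ is $G$-invariant. Write $p=\ell p_0$, where $\ell$ is a general linear form in $p$. Then $12\,d\log\ell-\vartheta$ is pulled back from $\PP(U)$.

Let $D$ be a prime divisor dominating $\PP(U)$, along which $\vartheta$ has a pole of order $\mu$. We claim that $\mu=1$ and that the residue is rational. Since $d\log\ell$ is closed, there are coordinates $(n,p_0)$ near a general point of $D=\{n=0\}$ in which $\ell$ depends on $n$ only. Then $\EE=n^\mu u(n)\,\partial/\partial n$ for a unit $u$. For a nonzero $x\in V^\vee$, the function $w=x(\EE z)$ is a nonzero solution, and is rational on $Z$. Expand it as $w=\sum_{m\ge m_0}n^mw_m(p_0)$, with $w_{m_0}\neq0$. Here $m_0>0$.

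If $\mu=1$, we may take $\ell=n^\rho$. Then $n^{m_0}w_{m_0}$ is a solution of weight $m_0/4\rho$ whose projectivization is algebraic. So $\rho\in\QQ$ by Lemma \ref{lem:monodromy}(ii).

If $\mu>1$, put $m_1=m_0+\mu-1$. By \eqref{eq:system}, $w_m$ is constant for $m<m_1$, while $w_{m_1}$ is a constant plus a nonzero multiple of
\[
\sum_\alpha\ip\alpha{w_{m_0}}\,\alpha\,\log\ip\alpha{p_0}.
\]
Take linear forms $\xi,\xi'$ on $U$ with values $1$ and $0$ on $w_{m_0}$. The coefficients of the Puiseux expansion of $\xi'(w)$ in powers of $\xi(w)$ are algebraic in $p_0$. That of $\xi(w)^{m_1/m_0}$ is $\xi'(w_{m_1})$ plus a constant. Hence every $\alpha$ with $\ip\alpha{w_{m_0}}\ne0$ is proportional to $w_{m_0}$. There are at least three such $\alpha$, so this is impossible, and the claim follows.

By \eqref{eq:galois}, $\vartheta$ comes from a closed rational form on $\PP^3$. So it can be written
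\[
\vartheta=\sum_{m\ge0}\rho_m\,d\log f_m+df,
\]
with rational functions $f_m$ and $f$, with $\rho_0\in\QQ$, and with the $\rho_m$ linearly independent over $\QQ$. By the claim, $f$ and the $f_m$ with $m>0$ are constant on each component $F$ of a general fibre of $\pi$. Thus $\vartheta'=\vartheta-\rho_0\,d\log f_0$ is pulled back from the base of the Stein factorization of $\pi$.

The form $\vartheta|_F=\rho_0\,d\log f_0|_F$ is nonzero, so it has poles. As $F$ has positive genus, it also has zeros. These sweep out a divisor $D'$ dominating the base, along which $p$ is holomorphic and ramified. Since $z$ is generically injective on $Z$, it is ramified as a function of $p$. By Lemma \ref{lem:branch}, some $v_j$ is constant on $D'$. On $D'$ we thus have $\vartheta=d\log(v_1v_2v_3/v_j^3)$, the logarithmic differential of an algebraic function. The same then holds for $\vartheta'$ on the base, and so for $\vartheta$ on $Z$. Hence $v_1v_2v_3$ is algebraic, and so is $p$.
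\end{proof}

\section{Expansions at infinity}\label{sec:infinity}

We now view $z$ as a multivalued algebraic map from $U$ to $A^4$. By Lemma \ref{lem:branch}, it is ramified only where roots or critical points of $P$ collide, or where some $v_j$ lies in a fixed finite set. We use repeatedly that meromorphic maps from complex manifolds to $A$ are holomorphic.

Near a general point of the plane at infinity of $U$, each branch of $z$ is a convergent Puiseux series
\begin{equation}\label{eq:expansion}
z=o+\sum_{k<0}z^{(k)},\qquad o\in V^4,\quad z^{(k)}\in V\otimes S_k .
\end{equation}
Indeed, the homogeneous terms are solutions, and they are algebraic because $\EE z$ is. We call \eqref{eq:expansion} an \emph{expansion}. Analytic continuation along the plane at infinity turns expansions into expansions. By Lemma \ref{lem:monodromy}, the only weights $k\ge-1/2$ that can occur in the sum are $-1/6$ and $-1/4$.

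\subsection{Following a wall}

Fix an expansion and a wall. Continue $z$ to the region where $|v_2|$ is large, $v_3/v_2$ lies in a small general disc, and $|s|<\varepsilon|v_2|$. There it is ramified only over finitely many values of $s$. After extracting a root of $v_2$, it thus becomes a single valued $A^4$-valued function of $(v_2,v_3)$ and of a point on a connected finite cover $s\colon B\to\PP^1$. Each point of $B$ over $s=\infty$, called an \emph{end}, gives rise to an expansion, and the given expansion is one of these.

For fixed finite $s$ we may instead develop $z$ in homogeneous functions of $(v_2,v_3)$, of weights $\le0$. We write $O(v^\kappa)$ for terms of weight at most $\kappa$.

\begin{lemma}\label{lem:wall}
There is a $V$-valued rational function $g$ on $B$, with poles only at the ends, such that
\begin{align}
z_c&=o_c+\phi(v_2,v_3)+h\,g+O(v^{-1}),\label{eq:zc}\\
z_a&=o_a+\int_\infty\frac{dg}{\sqrt{-2s}}+\phi'(v_2,v_3)+O(v^{-1/2}),\label{eq:za}
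\end{align}
where $\phi$ and $\phi'$ are finite sums of terms of negative weight. For the expansion at any end:
\begin{enumerate}[(i)]
\item near that end, $g=\mathrm{const}+\sum_k\sigma(z^{(k)})s^{k+1/2}$;
\item for $k>-1/2$, the weight $k$ terms of $\phi$ and $\phi'$ are the $c$'th and $a$'th components of the regular part of $z^{(k)}$, restricted to $s=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j=2,3$ we have $\partial_jz_c=O(v^{-1})$. By \eqref{eq:H}, $H_j=O(v^{-1/2})$ and $\partial_jH_1=O(v^{-3/2})$. So $H_1=\kappa+O(v^{-1/2})$ for a function $\kappa$ on $B$. Since $P''(y_1)(y_1-p_a)^2=-2s+O(v^{-1/2})$, we get
\[
\partial_1z_c=h\kappa+O(v^{-1}),\qquad\partial_1z_a=\kappa/\sqrt{-2s}+O(v^{-1/2}).
\]
The weight $-1/2$ term of $z_c$ is single valued and holomorphic on $B$ away from the ends. Hence so is a primitive $g$ of $\kappa\,ds$.

Near an end, $z$ is a convergent power series in roots of $1/s$ and $s/v_2$, with coefficients holomorphic in $v_3/v_2$. Collecting terms by total weight gives \eqref{eq:expansion}, and collecting them by weight in $(v_2,v_3)$ gives the present development. Comparing the two, with the local form of $z^{(k)}$ from Section \ref{sec:walls}, identifies the terms of weight zero and proves (i) and (ii). By (i), $g$ is meromorphic at the ends.
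\end{proof}

\subsection{Leading terms}

The next lemma is where we use that $z_c$ identifies $Z/G_c$ birationally with $A$, rather than with a cover of $A$.

\begin{lemma}\label{lem:leading}
Develop $z_c-o_c$ as in \eqref{eq:expansion} or as in \eqref{eq:zc}. Suppose that in some linear coordinates on $V$ the three leading terms are algebraically independent. Then, for every meromorphic germ $f$ at $o_c\in V$, the leading term of $f(z_c)$ is a rational function of these three.

This applies to rational functions of $[p]$ that are symmetric in the $p_d$ with $d\ne c$, to the components of $\EE z_c$, and to ratios of components of $\DD z_c$.
\end{lemma}

\begin{proof}
Write $f$ as a quotient of power series. By algebraic independence, their initial polynomials do not vanish on the leading terms. The listed functions are $G_c$-invariant rational functions on $Z$, so they come from $A$ by \eqref{eq:galois}.
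\end{proof}

Given an expansion, choose coordinates on $V$ such that the leading terms $\psi^1,\psi^2,\psi^3$ of $z-o$ are linearly independent in $\bigoplus S_k$. Let $W\subseteq S_{-1/6}$ and $W'\subseteq S_{-1/4}$ be the spans of those of weight $-1/6$ and $-1/4$. They do not depend on the coordinates. Put $L_c=\CC(\psi^1_c,\psi^2_c,\psi^3_c)$. Each wall not involving $c$ gives a valuation on $L_c$, the order in $s$.

\begin{lemma}\label{lem:quarter}
No expansion has $\dim W'=2$.
\end{lemma}

\begin{proof}
Suppose $\psi^1,\psi^2$ span $S_{-1/4}$, and let $k\ne-1/4$ be the weight of $\psi^3$. For any $c$, use the coordinates $u_d=1/\big(P'(p_c)(p_c-p_d)\big)$ with $d\ne c$, and put $\nabla=\sum\partial/\partial u_d$. The substitution $x=p_c-1/(P'(p_c)u)$ turns the integral \eqref{eq:integral} for $f=\psi_c$, in weight $\kappa$, into a multiple of $\int u^{-4\kappa-1}\prod(u-u_d)^\kappa\,du$. Hence
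\begin{equation}\label{eq:u}
u_d\frac{\partial(\nabla f)}{\partial u_d}=-(4\kappa+1)\frac{\partial f}{\partial u_d}+\kappa\nabla f .
\end{equation}
For general $\kappa$ the integrals span $\Sol_\kappa$, so by continuity \eqref{eq:u} holds for all solutions in all weights $\kappa\neq0$. The local exponents along $u_d=0$ are $0$, $0$ and $-3\kappa$.

For $\kappa=-1/4$, equation \eqref{eq:u} makes $\nabla f$ a constant multiple of $\prod u_d^{-1/4}$. The constant is zero for the solution $r$ of a wall not involving $c$, as $\nabla r_c$ is $s^{1/4}$ times a holomorphic function. Such solutions span $S_{-1/4}$, so $\nabla\psi^1_c=\nabla\psi^2_c=0$. On the other hand $\nabla\psi^3_c\ne0$ by \eqref{eq:u}. Also $\psi^1_c,\psi^2_c$ have independent differentials, since a solution of given weight is determined by $d\psi_c$ at one point. So Lemma \ref{lem:leading} applies.

Suppose $k=-1/6$. Choose a wall with $\sigma(\psi^3)\ne0$ and $\psi^3\notin\CC r$, and take $c$ accordingly. We may assume that $\psi^1=r$ and that $\psi^2$ is regular. The restriction of $\psi^3_c$ to $s=0$ is nonzero. It is not killed by $\nabla$, since otherwise \eqref{eq:u}, applied to the regular part, would make it constant. So the valuation is trivial on $\CC(\psi^2_c,\psi^3_c)$, and as $\psi^1_c$ has order $1/4$, the value group of $L_c$ is $\frac14\ZZ$. But $\DD\psi^3_c/\DD\psi^1_c\in L_c$ has order $1/3-1/4$, a contradiction.

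So $k<-1/2$. Let $t=\sum u_d$, and let $I_2,I_3$ be the basic symmetric polynomials in the $u_d$ killed by $\nabla$. By Lemma \ref{lem:leading}, $tI_2/I_3\in L_c$. Along a general orbit of $\nabla$, then, $t$ is a rational function of $\psi^3_c$. In other words, $\psi^3_c$ is a coordinate on its own Riemann surface over the $t$-line. Its only possible finite singularities are at $u_d=0$, and there it is a constant plus $O(u_d)$, because $-3k>1$. So it is unramified there. It is thus a polynomial in $t$, of degree one.

Applying $\nabla$ to \eqref{eq:u}, and using $\nabla^2\psi^3_c=0$ and $k\ne-1/2$, we find that $\nabla\psi^3_c$ is constant. Then \eqref{eq:u} shows that $\psi^3_c$ is a multiple of $t$. Hence $\psi^3$ is regular at all walls not involving $c$. Since $c$ was arbitrary, this contradicts Lemma \ref{lem:monodromy}(i).
\end{proof}

\begin{lemma}\label{lem:sixth}
No expansion has $\dim W=2$.
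\end{lemma}

\begin{proof}
Suppose $\psi^1,\psi^2$ span $W$, and let $k<-1/6$ be the weight of $\psi^3$. As $\frac13+\frac1{12}+\frac12<1$, Remark \ref{rem:count} provides a wall with $r\notin W$, with $\sigma(W)\ne0$, and with $\sigma(\psi^3)\ne0$. Say $\sigma(\psi^1)\ne0$.

The restrictions of $\psi^1_c,\psi^2_c$ to $s=0$ are algebraically independent. The Jacobian of the three $\psi^j_c$ with respect to $(s,v_2,v_3)$ therefore has order exactly $k-1/2$, and Lemma \ref{lem:leading} applies. The valuation is trivial on $K=\CC(\psi^1_c,\psi^2_c)$, so it defines a point on the $\psi^3_c$-line over $\overline K$. A local parameter there is $1/\psi^3_c$ if $k<-1/2$. If $k=-1/4$, it is $\psi^3_c$ minus an algebraic function of $\psi^1_c,\psi^2_c$; such a function is a power series in $s^{1/3}$, so this parameter has order $1/4$. In both cases the value group of $L_c$ is $(k+\frac12)\ZZ$. It contains the order $k+\frac16$ of $\DD\psi^3_c/\DD\psi^1_c$, and hence contains $1/3$. By Lemma \ref{lem:monodromy}(iii), this forces $k=-5/6$.

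Now $S_{-5/6}$ is the conjugate of $S_{-1/6}$. Keep $a,b,c$ fixed and vary the wall; all twelve lines $\CC r\subset S_{-1/6}$ occur. The conditions $r\in W$ and $\sigma(\psi^3)=0$ each confine $r$ to a plane. All remaining walls define the same place of $L_c/K$, namely the pole of $\psi^3_c$. The value of $\DD\psi^2_c/\DD\psi^1_c\in L_c$ at this place is $\sigma(\psi^2)/\sigma(\psi^1)$, unless $\sigma(W)=0$. So a single nonzero vector of $W$ is killed by $\sigma$ for all the remaining walls, which confines their $r$ to a third plane. This contradicts Remark \ref{rem:count}.
\end{proof}

Call an expansion \emph{good} if $\dim W=3$.

\begin{proposition}\label{prop:good}
There is a good expansion.
\end{proposition}

\begin{proof}
For each expansion, let $N\subseteq V^\vee$ be the annihilator of $z^{(-1/6)}$ and $z^{(-1/4)}$. It has dimension $3-\dim W-\dim W'$. Choose an expansion with $\dim N$ minimal, and suppose it is not good. By the last two lemmas, $W$ and $W'$ have dimension at most one, so there is a nonzero $x\in N$. Let $\psi$ be the leading term of $x(z-o)$. As $\frac1{12}+\frac16+\frac12<1$, there is a wall with $r\notin W$, $r\notin W'$ and $\sigma(\psi)\ne0$.

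Apply Lemma \ref{lem:wall}. By (ii) and the first two conditions, $N$ is the annihilator of the terms of $\phi$ of weights $-1/6$ and $-1/4$. By (ii) again, the space $N'$ belonging to any other end is contained in $N$. By (i) and the third condition, $x(g)$ is nonconstant, so it has a pole at some end. At that end $x(z^{(k)})\ne0$ for some $k>-1/2$, so $x\notin N'$. This contradicts minimality.
\end{proof}

\subsection{The classification}

In a good expansion, $z^{(-1/6)}$ identifies $V$ with $S_{-1/6}^\vee$. So $B_4$ acts on $V$ through $G_{25}$. For each wall, $(1-T)V$ is spanned by $\gamma=\sigma(z^{(-1/6)})\in V$.

\begin{proposition}\label{prop:invariant}
Consider a good expansion.
\begin{enumerate}[(i)]
\item For every wall there is a function $\tau$ on $B$ such that $s$ is a cubic polynomial in $\tau$ and $g=\tau\gamma+\mathrm{const}$.
\item Every $z^{(k)}\in V\otimes S_k$ is $B_4$-invariant.
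\end{enumerate}
\end{proposition}

\begin{proof}
The three $\psi^j_c$ have independent differentials. By Lemma \ref{lem:leading}, the leading terms of the components of $\EE z_c+\frac16(z_c-o_c)$ have weights in $\frac16\ZZ$. Hence $z^{(-1/4)}=0$.

Given a wall, choose coordinates $x^1,x^2,x^3$ on $V$ so that $\psi^1,\psi^2$ are regular and $\psi^3=r$. Put $\tau=x^3(g)$. By Lemma \ref{lem:wall}(ii), the expansion at every end has $\dim W\ge2$, so it is good by Lemma \ref{lem:sixth}. At every end, then, $x^3(z^{(-1/6)})$ is nonzero and has zero regular part. So $\tau$ grows like $s^{1/3}$ at every end, and it has no other poles.

In \eqref{eq:zc}, the leading terms of $x^1$ and $x^2$ are two independent functions of $(v_2,v_3)$, and that of $x^3$ is $h\tau$ plus a function of $(v_2,v_3)$. So Lemma \ref{lem:leading} applies. The symmetric function
\[
\Phi=v_1v_2v_3/(v_1+v_2+v_3)^3
\]
of $[p]$ has leading term $sv_2v_3/(v_2+v_3)^3$, and $\DD z_c=h\,dg/ds+O(v^{-1})$. Fixing general values of $v_2,v_3$, we conclude that $s$ and $dg/d\tau$ are rational functions of $\tau$. Then so is the algebraic function $g$. Both $s$ and $g$ are finite wherever $\tau$ is, so they are polynomials. Their growth at the ends shows that they have degrees $3$ and $1$. This proves (i).

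Regard $z^{(k)}$ as a map $S_k^\vee\to V$. By (i) and Lemma \ref{lem:wall}(i), it sends $\sigma$ into $\CC\gamma$ for every wall, and sends it to zero unless $k+\frac12\in\frac13\ZZ$. By Lemma \ref{lem:monodromy}, $z^{(k)}=0$ unless $k\equiv\pm1/6$ modulo $\ZZ$. For $k\equiv-1/6$ we have $S_k^\vee\cong V$, and $z^{(k)}$ is a linear map preserving each of the twelve lines of Remark \ref{rem:count}. So it is a scalar. For $k\equiv1/6$ it is an antilinear map preserving these lines. Evaluating on the basis vectors, on $(1,1,1)$ and on $(1,1,\omega)$ shows that it is zero.
\end{proof}

\begin{theorem}\label{thm:main}
Let $A$ be a complex abelian threefold. Then $\irr(A)=4$ if $A$ is isomorphic to $E_i^3$ or $E_\omega^3$, and $\irr(A)\ge5$ otherwise.
\end{theorem}

\begin{proof}
We have $\irr(A)\ge4$ by \cite{AP92}, and the two maps of degree four are given in Section \ref{sec:examples}. By Proposition \ref{prop:imprimitive}, it remains to show that a degree four map satisfying Condition \ref{condition} forces $A\cong E_\omega^3$.

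Fix a good expansion and any wall. By \eqref{eq:za} and Proposition \ref{prop:invariant},
\begin{equation}\label{eq:line}
z_a=o_a+\zeta\gamma+\phi'(v_2,v_3)+O(v^{-1/2}),\qquad\zeta=\int_\infty d\tau/w,
\end{equation}
where $w^2=-2s(\tau)$. Since $d\zeta$ has no poles on $B$, this equation defines an elliptic curve $B_0$. Let $\Lambda_0\subset\CC$ be the period lattice of $\zeta$.

We claim that $\Lambda_0\gamma\subset\Lambda$. Continue $z$ along a loop in $B_0$ with period $\lambda$, based near infinity, keeping $v_2,v_3$ fixed and large. Then $p$ and $g$ return to their initial values, and we reach another branch $\tilde z$. By Lemma \ref{lem:wall}, $\tilde z^{(-1/6)}=z^{(-1/6)}$ and $\sigma(\tilde z^{(k)})=\sigma(z^{(k)})$ for all $k$. By Proposition \ref{prop:invariant}(ii) and Schur's lemma, $\tilde z^{(k)}=z^{(k)}$ for all $k$. Thus $\tilde z_c=z_c$ and $\tilde z_a=z_a+\lambda\gamma$. A general point of $Z$ is determined by $z_c$ and $[p]$, because $G_c$ acts faithfully on $\PP(U)$. So $\lambda\gamma\in\Lambda$, as claimed.

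By \eqref{eq:galois}, we may regard $\Phi$ as a $\Lambda$-periodic meromorphic function of $z_a-o_a\in V$. By Proposition \ref{prop:invariant}(ii), continuing the expansion along pure braids transforms $z-o$ by the elements of $G_{25}$. So $\Phi$ is invariant under $G_{25}$. For $\nu\in\Lambda$, the vector $(1-T)\nu=\lambda\gamma$ is therefore also a period of $\Phi$.

Use the coordinates $x^j$ from the previous proof. Let $\Phi_0(x^1,x^2;x^3)$ be the initial term of $\Phi$ along the line $\CC\gamma=\{x^1=x^2=0\}$. It has period $\lambda$ in $x^3$. The leading terms $\phi^1,\phi^2$ of $x^1(\phi')$ and $x^2(\phi')$ are algebraically independent, by Lemma \ref{lem:wall}(ii). So substituting \eqref{eq:line} into $\Phi$ gives
\[
\Phi_0(\phi^1,\phi^2;\zeta)=s\,v_2v_3/(v_2+v_3)^3 .
\]
Hence $\lambda$ is a period of $s$ as a function of $\zeta$. The set of poles of this function is $\Lambda_0$. So $\lambda\in\Lambda_0$, and $(1-T)\nu\in\Lambda$.

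Thus $\Lambda$ is stable under every $T$, and so under $G_{25}$. This group contains the scalar $\omega$, the product of three reflections in orthogonal lines. So $\Lambda$ is a free $\ZZ[\omega]$-module, and $A\cong E_\omega^3$.
\end{proof}

\begin{remark}
If $E$ is an elliptic curve and $S$ is an abelian surface with $\irr(S)=3$, then $\irr(E\times S)\le6$. Combining the theorem with \cite{lee,HJY}, we see that every product of three elliptic curves has degree of irrationality $5$ or $6$, unless it is isomorphic to $E_i^3$ or $E_\omega^3$.
\end{remark}

\section{Examples}\label{sec:examples}

\subsection{The Gaussian threefold}

The quotient of $E_i^3$ by scalar multiplication with $i$ is the Ueno--Campana threefold. Catanese--Oguiso--Truong \cite{COT} showed that it is unirational, and Colliot-Th\'el\`ene \cite{CT} showed that it is rational. The quotient map has degree four.

\subsection{The Eisenstein threefold}

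Write $E=E_\omega$ as $Y^2=X^3+1$, with $\omega$ acting by $(X,Y)\mapsto(\omega X,Y)$. Let $m(x_1,x_2)=(Y_1-Y_2)/(X_1-X_2)$ be the slope of the chord through $x_1,x_2\in E$. We claim that
\[
\varphi\colon E^3\dashrightarrow\CC^3,\qquad\varphi=\big(m(x_1,x_2),\ m(x_2,x_3),\ m(x_3,\omega x_1)\big)
\]
is dominant of degree four.

The first component has a pole along the surface $x_2=-x_1$. On this surface the other two become
\[
\frac{Y_3+Y_1}{X_3-X_1}\qquad\text{and}\qquad\frac{Y_3-Y_1}{X_3-\omega X_1},
\]
with product $X_3-\omega^2X_1$. The first of these has a pole along the curve $x_3=x_1$, on which the product is nonconstant. So the two are algebraically independent, and $\varphi$ is dominant.

The polar divisor of $m$ on $E^2$ is the sum of the curves $x_1=0$, $x_2=0$ and $x_1+x_2=0$, and has self-intersection $6$. In suitably scaled linear coordinates at the origin,
\[
m=\frac{Q(t_1,t_2)+\cdots}{t_1t_2(t_1+t_2)},\qquad Q(t_1,t_2)=t_1^2+t_1t_2+t_2^2 .
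\]
The zero and polar divisors meet there with multiplicity $6$, so the origin is the only point of indeterminacy of $m$. It follows that three general level surfaces $D_1,D_2,D_3$ of the components of $\varphi$ meet only in a fibre of $\varphi$ and at the origin.

The kernels of three $\ZZ[\omega]$-linear forms on $E^3$ have intersection number $|\det|^2$. Summing over the $27$ ways to choose one form from each of
\[
\{x_1,\ x_2,\ x_1+x_2\},\qquad\{x_2,\ x_3,\ x_2+x_3\},\qquad\{x_3,\ x_1,\ x_3+\omega x_1\}
\]
gives $D_1D_2D_3=15$. At the origin the $D_j$ have multiplicity two, with tangent cones $Q(t_1,t_2)$, $Q(t_2,t_3)$ and $Q(t_3,\omega t_1)$. These have exactly three common zeros in $\PP^2$, namely those where $(t_2/t_1,\,t_3/t_2,\,\omega t_1/t_3)$ is a permutation of $(\omega,\omega,\omega^2)$. Blowing up the origin, we see that it contributes at least $8+3$ to the intersection number. Hence $\deg\varphi\le15-11=4$, and equality holds by \cite{AP92}.

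\end{document}
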